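\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\Af}{\mathbb A_f}
\newcommand{\Sch}{\mathcal S}
\newcommand{\FA}{\mathcal F_A}
\newcommand{\FV}{\mathcal F_V}
\newcommand{\Ord}{\mathcal O}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\diag}{diag}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Base change and diagonal periods]{Base Change in Every Degree and the Modularity of its Diagonal Periods: An approach through Euclid's algorithm}
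\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{base change, Hilbert modular forms, periods, beyond endoscopy}

\begin{abstract}
Let $f$ be a cuspidal eigenform of weight $k$ on $SL_2(\Z)$. To each monic $P\in\Z[x]$ of degree $d$ with distinct real roots we attach an explicit Hilbert cusp form for the order $\Z[x]/(P)$, equal to the base change of $f$ when the order is maximal. We prove that the diagonal periods of these forms, summed over all $P$, give a Jacobi cusp form of weight $k\binom d2+\frac d2$. For $d=2$ this is the classical link between the Doi--Naganuma and Shimura lifts. For $d\ge5$ it gives exact relations among nonsolvable base changes to different fields.

The proof uses Dieulefait's theorem that the base changes exist. In the other direction, we show that base change to all totally real fields is equivalent to a Poisson summation formula for the ordinary Fourier transform on matrices.
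\end{abstract}
\maketitle

\section{Introduction}

Langlands's beyond endoscopy proposal \cite{L} asks for functorial transfers to be found through summation formulas. Quadratic base change is a case where this can be done. Herman \cite{H} averages the Asai L-function \cite{A} over the spectrum of a real quadratic field. After Poisson summation he exchanges two moduli by a reciprocity law, and an identity of Zagier \cite{Z} then produces the Kuznetsov formula over $\Q$.

Several explicit facts stand behind this case. The Doi--Naganuma lift \cite{DN} of a cusp form $f$ has Fourier coefficients given by a divisor sum. The residue of Asai's L-function is a period along a modular curve. Finally, the lifts of $f$ to different quadratic fields are tied together: their restrictions to the diagonal are the Shimura lifts of a single form of half-integral weight \cite{C1}, \cite{KZ}, \cite{Ci}.

One of the main hopes for beyond endoscopy is to reach extensions that are not solvable; see Getz and Herman \cite{GH}. For holomorphic forms and totally real fields the base change is known to exist, by work of Dieulefait \cite{Di}. His proof goes through congruences of Galois representations and treats one field at a time. It does not suggest a summation formula, or any relation between lifts to unrelated fields.

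In this paper we show that both exist in every degree. We give a Doi--Naganuma formula for every totally real monogenic order. We prove that the generating series of the diagonal restrictions, over all such orders of a given degree, is modular in a second variable. We then prove that base change to all totally real fields is equivalent to a Poisson formula whose statement involves neither number fields nor Bessel transforms. The reciprocity law we use is one step of Euclid's algorithm for polynomials, which passes from an algebra of degree $d$ to one of degree $d-1$.

We fall short of two larger goals. We do not continue the Asai Euler product of degree $2^d$. Nor do we construct nonsolvable base change analytically, since our proof of the Poisson formula takes Dieulefait's theorem as input.

\section{Setup of the problem}\label{sec:setup}

Write $e(x)=e^{2\pi ix}$. For a monic polynomial $P$ with roots $x_1,\dots,x_d$ put $p_j(P)=\sum_i x_i^j$.

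\begin{definition}
A \emph{positive pair} of degree $d$ consists of $P,R\in\Q[x]$, with $P$ monic of degree $d$, such that
\[
\frac{R(x)}{P(x)}=\sum_{i=1}^d\frac{\xi_i}{x-x_i}
\]
with distinct real $x_i$ and all $\xi_i>0$. It is \emph{integral} if $P,R\in\Z[x]$. We put
\[
t(R)=\sum_i\xi_i,\qquad \rho(P,R)=\prod_i|R(x_i)|=\disc(P)\prod_i\xi_i .
\]
\end{definition}

Thus $t(R)$ is the coefficient of $x^{d-1}$ in $R$, the roots of $R$ interlace those of $P$, and $\rho$ is the absolute value of the resultant. In degree $0$ there is the single pair $(1,0)$, with $t=0$ and $\rho=1$.

Let $f=\sum a(n)e(n\tau)$ be a normalized cuspidal eigenform of weight $k$ on $SL_2(\Z)$. Let $\alpha,\beta$ be completely multiplicative functions with $\alpha(p)+\beta(p)=a(p)$ and $\alpha(p)\beta(p)=p^{k-1}$. For an integral positive pair the ring $Z=\Z[x]/(P,R)$ has $\rho(P,R)$ elements, and we set
\begin{equation}\label{eq:af}
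a_f(P,R)=\sum_{I\text{ ideal of }Z}\alpha(|I|)\,\beta(|Z/I|).
\end{equation}
By Lemma \ref{lem:basic} this does not depend on the ordering of $\alpha(p),\beta(p)$. If $Z$ is cyclic as a group, for instance if the resultant is squarefree, it equals $a(\rho(P,R))$.

For $\boldsymbol\tau\in\HH^d$, $\tau,\sigma\in\HH$ and $z\in\C$ define
\begin{align*}
F_P(\boldsymbol\tau)&=\sum_R a_f(P,R)\,e(\xi_1\tau_1+\dots+\xi_d\tau_d),\\
\Omega_d(\tau,\sigma,z)&=\sum_P F_P(\tau,\dots,\tau)\,e\big(\tfrac12p_2(P)\sigma+p_1(P)z\big),
\end{align*}
where $(P,R)$ runs over integral positive pairs of degree $d$. Every totally real field of degree $d$ occurs in $\Omega_d$ as $\Q[x]/(P)$. Put
\[
\kappa=k\binom d2+\frac d2,\qquad J_d(\sigma,z)=\sigma^{k\binom d2}\Big(\frac\sigma i\Big)^{d/2}e\Big(\frac{dz^2}{2\sigma}\Big).
\]

\begin{theorem}\label{thm:classical}
Let $d\ge2$.
\begin{enumerate}
\item Each $F_P$ is a Hilbert cusp form of parallel weight $k$ for $SL_2(\Z[x]/(P))$. If $\Z[x]/(P)$ is the ring of integers of a field $K$, it is the base change of $f$ to $K$.
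\item In $\tau$, the series $\Omega_d$ is a cusp form of weight $dk$ on $SL_2(\Z)$. In $(\sigma,z)$ it satisfies
\begin{equation}\label{eq:main}
\Omega_d\Big(\tau,-\frac1\sigma,\frac z\sigma\Big)=J_d(\sigma,z)\,\Omega_d(\tau,\sigma,z).
\end{equation}
It is a Jacobi cusp form of weight $\kappa$ and index $d/2$ on the theta group, with the multiplier of $\vartheta^d$, where $\vartheta(\sigma,z)=\sum_{c\in\Z}e(c^2\sigma/2+cz)$.
\end{enumerate}
\end{theorem}

Let $\langle F_P,g\rangle$ denote the Petersson product of $F_P(\tau,\dots,\tau)$ with a cusp form $g$ of weight $dk$ on $SL_2(\Z)$. Let $C(t,n)$ be the sum of $a_f(P,R)$ over the integral positive pairs of degree $d$ with $t(R)=t$ and $p_2(P)=n$.

\begin{cor}\label{cor:main}
Let $d\ge2$.
\begin{enumerate}
\item The series $\Lambda(s)=\pi^{-s}\Gamma(s)\sum_P\langle F_P,g\rangle\,p_2(P)^{-s}$ continues to an entire function, and $\Lambda(s)=i^{k\binom d2}\Lambda(\kappa-s)$.
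\item We have $\sum_{n\le N}|C(t,n)|^2\ll_{f,d,\epsilon}t^{dk-1+\epsilon}N^\kappa$. If $d$ is even, then
\[
C(t,n)\ll_{f,d,\epsilon}t^{(dk-1)/2+\epsilon}\,n^{(\kappa-1)/2+\epsilon}.
\]
\end{enumerate}
\end{cor}

\begin{remark}
A volume count suggests that $C(t,n)$ has about $t^{d-1}n^{d^2/2-1}$ terms, of size about $(t^dn^{d(d-1)/2})^{(k-1)/2}$. The exponents in (2) are exactly those of square-root cancellation, in both variables.
\end{remark}

The full result, which allows arbitrary test functions at the finite places and includes the converse, is Theorem \ref{thm:main}.

\section{Relation to other papers on base change and periods}

For $d=2$, Theorem \ref{thm:classical} is a form of classical results. The lift goes back to \cite{DN}, and explicit versions to Zagier \cite{Z} and Cohen \cite{C1}. Its link with the Shimura lift begins with an identity of Selberg for $f^2$; see \cite{Ci}, \cite{KZ}, \cite{C2}. We compare the two in Section \ref{sec:check}. In higher degree, diagonal restrictions of theta and Eisenstein series have been studied, for example in \cite{BL}. We have not found in the literature a modularity theorem for base changes of cusp forms in which a field of arbitrary degree varies.

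Our local tools come from the relative trace formula of Jacquet and Rallis \cite{JR}. Yun \cite{Y} interprets its orbital integrals as lattice counts. Their descent and their behavior under partial Fourier transforms were developed by W.~Zhang \cite{Zh1}, and Beuzart-Plessis \cite{BP} combines a descent like that of Section \ref{sec:t} with the Weil representation. In \cite{Zh2}, fixing a characteristic polynomial produces a Hilbert modular form, as it does in our Section \ref{sec:P}.

In those global applications the orbital integrals are twisted by a Hecke character, and Fourier invariance comes from ordinary Poisson summation \cite{Zy}. We twist instead by the Satake parameters of a cusp form. The resulting character is not automorphic, so ordinary Poisson summation does not apply, and base change takes its place.

That functoriality should be equivalent to Poisson formulas is an idea of Braverman--Kazhdan \cite{BK} and L.~Lafforgue \cite{La}. Their Fourier transforms depend on the transfer. Ours is the usual one.

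\section{Details of Paper}\label{sec:details}

The mechanism is visible in the coefficient of $e(\tau)$ in $\Omega_d$. There $R=Q$ is monic, and we can divide:
\[
P=(x-c)Q-S,\qquad c\in\Z .
\]
The pair $(Q,S)$ is positive of degree $d-1$. It generates the same ideal as $(P,Q)$, so $a_f(P,Q)=a_f(Q,S)$. Also $p_2(P)=c^2+p_2(Q)+2t(S)$. The coefficient of $e(\tau)$ is therefore
\[
\vartheta(\sigma,z)\,\Omega_{d-1}(\sigma,\sigma,z).
\]
So modularity in \emph{both} variables in degree $d-1$ gives modularity of this coefficient in $\sigma$. When $t(R)>1$ the division introduces denominators. We absorb them in a test function, which is why we work adelically.

Section \ref{sec:prelim} sets up the adelic objects and Section \ref{sec:explicit} states the main theorem. Section \ref{sec:check} checks the quadratic case. Section \ref{sec:lemmas} treats Euclid's step and the lattice counts. In Sections \ref{sec:P} and \ref{sec:t} we expand the series in two ways, fixing first $P$ and then $t(R)$. Section \ref{sec:together} runs the induction, and Section \ref{sec:converse} reverses it.

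\section{Preliminaries}\label{sec:prelim}

Let $\Af$ be the finite adeles of $\Q$, and let $\psi$ be the character of $\Af$ with $\psi(r)=e(-r)$ for $r\in\Q$. We write $\Sch$ for locally constant functions of compact support. All Fourier transforms use self-dual measures.

\subsection{Local data and base change}

\begin{definition}
A \emph{datum} is an integer $k\ge2$ and two continuous unitary characters $\mu,\nu$ of $\Af^\times$ with $\mu\nu(r)=\sgn(r)^k$ for $r\in\Q^\times$.
\end{definition}

We do not assume that $\mu$ or $\nu$ comes from a Hecke character. For a totally real field $K$ with norm $N$, let $\Pi_K$ be the representation of $GL_2(\mathbb A_K)$ whose finite components are the principal series $\pi(\mu\circ N,\nu\circ N)$ and whose real components are the discrete series of weight $k$. We say the datum \emph{has a base change to $K$} if $\Pi_K$ is cuspidal automorphic. For a product of fields we require this for each factor.

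A newform of weight $k\ge2$ that is in the principal series at every prime defines a datum, the characters being unitary by the Ramanujan conjecture \cite{De}, \cite{Ca}. For $f$ as in Section \ref{sec:setup} they are unramified, with
\begin{equation}\label{eq:satake}
\mu_p(p)=p^{-(k-1)/2}\alpha(p),\qquad \nu_p(p)=p^{-(k-1)/2}\beta(p).
\end{equation}

\begin{theorem}[{\cite[Theorem 1.2]{Di}}]\label{thm:di}
For every newform of weight $k\ge2$ and every totally real field $K$, there is a Hilbert newform over $K$ whose $\ell$-adic representations are the restrictions to $K$ of those of the given newform.
\end{theorem}

This Hilbert newform has parallel weight $k$. By local-global compatibility \cite{Ca}, \cite{T}, its finite components are the local base changes. Hence a datum defined by a newform has a base change to every totally real field.

\subsection{Hilbert modular forms from Schwartz functions}

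Let $K$ be a product of totally real fields, of total degree $d$, and put $K_f=K\otimes\Af$. The Weil representation $r$ of $SL_2(K_f)$ on $\Sch(K_f^2)$ is given by
\[
r(n(b))\phi(v,w)=\psi(\Tr bvw)\phi(v,w),\qquad r(m(a))\phi(v,w)=|a|\phi(av,aw),
\]
\[
r(\iota)^{-1}\phi(v,w)=\widehat\phi(v,w)=\int\phi(v',w')\,\psi(\Tr(vw'+v'w))\,dv'dw'.
\]
Here $n(b)=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$, $m(a)=\diag(a,a^{-1})$ and $\iota=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. Fix a Haar measure on $K_f^\times$ and put
\begin{align*}
w_\phi(\xi)&=\int_{K_f^\times}\phi(u\xi,u^{-1})\,\mu(N(u\xi))\,\nu(Nu)^{-1}\,du,\\
F_\phi(\boldsymbol\tau)&=\sum_{\xi\in K,\ \xi\gg0}w_\phi(\xi)\,(N\xi)^{(k-1)/2}\,e(\xi_1\tau_1+\dots+\xi_d\tau_d).
\end{align*}
The series converges, since $w_\phi$ is supported in a lattice and is bounded by a divisor function.

We use the following result of Jacquet and Langlands \cite[\S\S1, 3]{JL}. There is a linear map $\phi\mapsto W_\phi$ onto the Whittaker model of the finite part of $\Pi_K$. It carries $r$ to right translation, and $W_\phi(\diag(\xi,1))=|\xi|^{1/2}w_\phi(\xi)$.

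\begin{lemma}\label{lem:hilbert}
The identity
\begin{equation}\label{eq:equiv}
F_\phi|_k\gamma=F_{r(\gamma)^{-1}\phi}\qquad\text{for all }\phi
\end{equation}
holds for every upper triangular $\gamma\in SL_2(K)$. It holds for $\gamma=\iota$ if and only if the datum has a base change to $K$, and then it holds for all $\gamma\in SL_2(K)$.
\end{lemma}

\begin{proof}
For $n(b)$ the identity is immediate. For $m(a)$ it follows from
\[
w_{r(m(a))^{-1}\phi}(\xi)=|Na|_\infty\,\mu\nu(Na)\,w_\phi(\xi/a^2)
\]
and $\mu\nu(Na)=\sgn(Na)^k$. These elements and $\iota$ generate $SL_2(K)$.

Let $W_\infty$ be the archimedean Whittaker function of lowest weight, normalized so that $W_\infty(\diag(y,1))=\prod y_i^{k/2}e^{-2\pi y_i}$ for $y\gg0$. It vanishes at the other $y$. Put
\[
U_\phi(g)=\sum_{\xi\in K^\times}(W_\infty\otimes W_\phi)(\diag(\xi,1)g).
\]
On $SL_2(\R)^d$ this is the usual lift of $F_\phi$. If $\Pi_K$ is cuspidal automorphic, then $U_\phi$ is the Fourier expansion of a cusp form. It is then left invariant under $SL_2(K)$, which gives \eqref{eq:equiv}.

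Conversely, \eqref{eq:equiv} for all $\gamma$ says that $U_\phi(\gamma g)=U_\phi(g)$ for $\gamma\in SL_2(K)$ and $g\in SL_2(\R)^d\times GL_2(K_f)$. The function $U_\phi$ has a central character and is left invariant under the diagonal matrices over $K$. Their determinants take all signatures. So $U_\phi$ is left invariant under $GL_2(K)$ everywhere. It has moderate growth and no constant term, and thus realizes $\Pi_K$ among cusp forms, as in \cite[\S11]{JL}.
\end{proof}

\subsection{Orbital integrals}

Let $X_d$ be the space of triples $y=(A,v,w)$, with $A\in M_d$ a square matrix, $v$ a column and $w$ a row. The group $GL_d$ acts by $g\cdot y=(gAg^{-1},gv,wg^{-1})$. The \emph{invariants} of $y$ are the polynomials $P,R$ given by
\[
P=\det(x-A),\qquad R/P=w(x-A)^{-1}v .
\]
Let $\delta^+(y)$ be the determinant with columns $v,Av,\dots,A^{d-1}v$, and $\delta^-(y)$ the one with rows $w,wA,\dots,wA^{d-1}$.

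Suppose $(P,R)$ is positive. Then $wA^jv=\sum_i\xi_ix_i^j$, so
\[
\delta^+\delta^-=\det(wA^{i+j}v)_{0\le i,j<d}=\rho(P,R)\ne0.
\]
In the basis $A^jv$ the triple is determined by $(P,R)$. Hence the rational triples with these invariants form one $GL_d(\Q)$-orbit.

To exhibit this orbit, let $K=\Q[x]/(P)$ and let $\theta$ be the class of $x$. Identify columns with $K$ by the basis $1,\theta,\dots,\theta^{d-1}$, and rows with $K$ by the trace form. Let $A_P$ be multiplication by $\theta$. Then $(A_P,v,w)$ has invariants $(P,R)$ exactly when
\begin{equation}\label{eq:xi}
vw=\xi:=R(\theta)/P'(\theta).
\end{equation}
For fixed $P$, the map $R\mapsto\xi$ is a bijection from positive pairs onto the totally positive elements of $K$.

Let $G_d=GL_d(\Af)$, with the measure giving $GL_d(\widehat\Z)$ volume $1$. For $\Phi\in\Sch(X_d(\Af))$ and rational $y$ with invariants $(P,R)$, put
\[
O(\Phi;P,R)=\int_{G_d}\Phi(g\cdot y)\,\omega(g\cdot y)\,dg,\qquad \omega=\mu(\delta^+)\,\nu(\delta^-).
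\]
This is independent of $y$. Note that $\omega(g\cdot y)=\mu\nu^{-1}(\det g)\,\omega(y)$.

We need two partial Fourier transforms. The transform $\FA$ is taken in $A$, with kernel $\psi(\Tr AA')$. The transform $\FV$ is taken in $(v,w)$, with kernel $\psi(wv'+w'v)$. They commute with each other and with $G_d$. Both fix the characteristic function $\Phi^0$ of $X_d(\widehat\Z)$.

\section{Explicit main result}\label{sec:explicit}

Fix a datum. For $\Phi\in\Sch(X_d(\Af))$ define
\[
\Omega_d(\Phi;\tau,\sigma,z)=\sum_{(P,R)}O(\Phi;P,R)\,\rho(P,R)^{\frac{k-1}2}\,e\big(t(R)\tau+\tfrac12p_2(P)\sigma+p_1(P)z\big),
\]
the sum being over all positive pairs of degree $d$. For $d=0$ the space $X_0$ is a point and $\Omega_0(\Phi)$ is the constant $\Phi$.

For $\Psi\in\Sch(M_d(\Af))$ and $c\in\Q$, define $\Psi_c$ on $X_{d-1}(\Af)$ by
\[
\Psi_c(A,v,w)=\Psi\begin{pmatrix}c&w\\v&A\end{pmatrix},
\]
and put
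\[
\Theta_d(\Psi;\sigma,z)=\sum_{c\in\Q}e(\tfrac12c^2\sigma+cz)\,\Omega_{d-1}(\Psi_c;\sigma,\sigma,z).
\]
This is a weighted sum of orbital integrals of $\Psi$ over $GL_{d-1}(\Q)$-conjugacy classes of rational matrices. Let $\widehat\Psi$ be the Fourier transform of $\Psi$ for the trace form.

\begin{theorem}\label{thm:main}
For every datum and every $n\ge1$, the following are equivalent.
\begin{enumerate}
\item The datum has a base change to every totally real field of degree less than $n$.
\item For $1\le d\le n$ and all $\Psi\in\Sch(M_d(\Af))$,
\begin{equation}\tag{$\mathrm P_d$}
\Theta_d(\Psi;-1/\sigma,z/\sigma)=J_d(\sigma,z)\,\Theta_d(\widehat\Psi;\sigma,z).
\end{equation}
\end{enumerate}
When they hold, we have for all $\Phi$
\begin{align}
\Omega_d(\Phi;-1/\tau,\sigma,z)&=\tau^{dk}\,\Omega_d(\FV\Phi;\tau,\sigma,z)&&(d<n),\tag{$\mathrm V_d$}\\
\Omega_d(\Phi;\tau,-1/\sigma,z/\sigma)&=J_d(\sigma,z)\,\Omega_d(\FA\Phi;\tau,\sigma,z)&&(d\le n).\tag{$\mathrm A_d$}
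\end{align}
In particular, all three identities hold in every degree for a newform of weight $k\ge2$ that is in the principal series at every prime.
\end{theorem}

\section{The quadratic case}\label{sec:check}

This section is a check on the normalizations and is not used later. Let $P=x^2-bx+c$ have discriminant $D>0$, and let $R=tx-s$. With $m=2s-bt$, the pair is positive when $t>0$ and $m^2<t^2D$, and then $\rho=(t^2D-m^2)/4$.

If $t=1$ the ring $\Z[x]/(P,R)$ is cyclic. So the first coefficient of $F_P(\tau,\tau)$ is
\[
h(D)=\sum_{m\equiv D\,(2)}a\Big(\frac{D-m^2}4\Big).
\]
This is the $D$-th coefficient of $f(4\sigma)\sum_me(m^2\sigma)$, a cusp form of weight $k+\frac12$.

Now let $D$ be fundamental. Considering split, inert and ramified primes in \eqref{eq:af} gives the Doi--Naganuma formula
\[
a_f(P,R)=\sum_{j\mid(t,s)}\chi_D(j)\,j^{k-1}a(\rho/j^2).
\]
The $t$-th coefficient of $F_P(\tau,\tau)$ is therefore $\sum_{j\mid t}\chi_D(j)j^{k-1}h(t^2D/j^2)$, which is that of the $D$-th Shimura lift. Finally $\frac12p_2(P)=(b^2+D)/4$. The sum over $b$ adds weight $\frac12$, in agreement with $\kappa=k+1$.

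\section{Number-theoretic lemmas}\label{sec:lemmas}

We begin with the reciprocity law.

\begin{lemma}\label{lem:euclid}
Let $d\ge1$. The formulas
\[
R=tQ,\qquad P=(x-c)Q-S
\]
give a bijection between positive pairs $(P,R)$ of degree $d$ and triples consisting of $t\in\Q_{>0}$, $c\in\Q$ and a positive pair $(Q,S)$ of degree $d-1$. We have $t(R)=t$ and
\[
p_1(P)=c+p_1(Q),\quad p_2(P)=c^2+p_2(Q)+2t(S),\quad \rho(P,R)=t^d\rho(Q,S).
\]
\end{lemma}

\begin{proof}
Division with remainder determines $t,c,Q,S$ from $(P,R)$, and
\[
tP/R=x-c-S/Q .
\]
If $(P,R)$ is positive, then $R/P$ has negative derivative and has one zero between each two consecutive poles. So $Q$ has $d-1$ simple real roots, and $tP/R$ has negative residues there. Thus $(Q,S)$ is positive.

If $(Q,S)$ is positive, then $x-c-S/Q$ has positive derivative and runs from $-\infty$ to $\infty$ on each of the $d$ intervals cut out by the roots of $Q$. So $P$ has $d$ simple real roots, and $R/P$ has positive residues there.

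The formulas for $p_1$ and $p_2$ come from the coefficients of $x^{d-1}$ and $x^{d-2}$. Finally, if $y_j$ are the roots of $Q$, then $\prod_i|Q(x_i)|=\prod_j|P(y_j)|=\prod_j|S(y_j)|$.
\end{proof}

\begin{lemma}\label{lem:basic}
For the datum \eqref{eq:satake}, the number $O(\Phi^0;P,R)\rho(P,R)^{(k-1)/2}$ equals $a_f(P,R)$ if the pair is integral, and is $0$ otherwise. It is unchanged on exchanging $\alpha(p)$ and $\beta(p)$ at any prime.

For every datum and every $\Phi$, the integrals $O(\Phi;P,R)$ converge absolutely. The series $\Omega_d(\Phi)$ converges absolutely and locally uniformly, and the pairs occurring in it have bounded denominators.
\end{lemma}

\begin{proof}
Integral triples have integral invariants, so assume the pair is integral. Take $y=(A_P,1,\xi)$ and $\Ord=\Z[\theta]$. Cosets $GL_d(\widehat\Z)g$ correspond to lattices $L=K\cap g^{-1}\widehat\Z^d$. The triple $g\cdot y$ is integral exactly when $\theta L\subset L$, $1\in L$ and $\Tr(\xi L)\subset\Z$. The trace dual of $\Ord$ is $P'(\theta)^{-1}\Ord$. So the conditions say that $L$ is an $\Ord$-module with
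\[
\Ord\subset L\subset R(\theta)^{-1}\Ord .
\]
Such $L$ correspond to the ideals $I=R(\theta)L/R(\theta)\Ord$ of $Z$. The idele $\delta^+(g\cdot y)$ has the same valuations as $[L:\Ord]=|I|$. Since $\delta^+\delta^-=\rho=|Z|$, the idele $\delta^-(g\cdot y)$ has those of $|Z/I|$. This gives \eqref{eq:af}. The involution $L\mapsto\xi^{-1}L^\vee$, where $L^\vee$ is the trace dual, exchanges $|I|$ and $|Z/I|$. It can be applied at one prime at a time, which gives the symmetry.

A general $\Phi$ is bounded and is supported in $M^{-1}X_d(\widehat\Z)$ for some integer $M$. The triple $My$ has invariants $M^dP(x/M)$ and $M^{d+1}R(x/M)$, so the denominators are bounded. Each ideal in the count above is a subgroup with at most $d$ generators. As $|\omega|=1$, we get $O(\Phi;P,R)\ll_\Phi\rho(P,R)^d$. Finally $|x_i|^2\le p_2(P)$ and $0<\xi_i\le t(R)$. So the coefficients of $P$ and $R$ are bounded polynomially in $p_2(P)$ and $t(R)$, and convergence follows.
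\end{proof}

In particular $\Omega_d(\Phi^0)$ is the series $\Omega_d$ of Section \ref{sec:setup}. The next lemma lets us hold part of a triple fixed. Let $e_1$ and $e_1^*$ be the first standard column and row.

\begin{lemma}\label{lem:cutoff}
Let $(Y,y_0,H)$ be one of the following:
\begin{enumerate}
\item $Y=M_d$, $y_0=A_P$ with $P$ separable, and $H=K_f^\times$;
\item $Y$ the space of pairs $(v,w)$, $y_0=(te_1,e_1^*)$ with $t\in\Q^\times$, and $H=G_{d-1}$.
\end{enumerate}
Then $g\mapsto g\cdot y_0$ identifies $G_d/H$ with a closed subspace of $Y(\Af)$. For every compact $C\subset Y(\Af)$ there is $\eta\in\Sch(G_d)$ with $\int_H\eta(gh)\,dh=1$ whenever $g\cdot y_0\in C$. For any such $\eta$, and any integrable $E$ supported on these $g$,
\begin{equation}\label{eq:unfold}
\int_{G_d}E(g)\,dg=\int_{G_d}\eta(g)\int_HE(gh)\,dh\,dg .
\end{equation}
\end{lemma}

\begin{proof}
The group $GL_d(\Q_p)$ acts transitively on the closed set $\det(x-A)=P$, respectively $wv=t$. By the open mapping theorem, this set is homeomorphic to the quotient by the stabilizer.

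For almost all $p$, the group $GL_d(\Z_p)$ is transitive on its integral points. In case (1) this is because $\Z_p[\theta]$ is maximal, so every $\theta$-stable lattice is free of rank one over it. In case (2) it is because $t$ is a unit, so $\Z_p^d=\Z_pv\oplus\ker w$. Taking restricted products proves the first claim.

Thus $C$ has compact preimage in $G_d/H$. Averaging over $H$ maps $\Sch(G_d)$ onto $\Sch(G_d/H)$, which gives $\eta$. Both groups are unimodular, so \eqref{eq:unfold} follows from Fubini's theorem.
\end{proof}

\section{Fixing the polynomial}\label{sec:P}

Fix a monic $P\in\Q[x]$ of degree $d$ with distinct real roots, and let $K=\Q[x]/(P)$. Given $\Phi$, let $C$ be the projection of its support to $M_d(\Af)$. Choose $\eta$ by Lemma \ref{lem:cutoff}(1), and put
\begin{equation}\label{eq:phiP}
\Phi_P(v,w)=\int_{G_d}\Phi(g\cdot(A_P,v,w))\,\omega(g\cdot(A_P,1,1))\,\eta(g)\,dg .
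\end{equation}
The integral is a finite sum, so $\Phi_P\in\Sch(K_f^2)$. The function $\FV\Phi$ has the same $C$, and we use the same $\eta$ for it.

\begin{prop}\label{prop:P}
We have $(\FV\Phi)_P=\widehat{\Phi_P}$ and $O(\Phi;P,R)=w_{\Phi_P}(\xi)$, with $\xi$ as in \eqref{eq:xi}. Consequently
\begin{equation}\label{eq:byP}
\Omega_d(\Phi;\tau,\sigma,z)=\sum_P\disc(P)^{\frac{k-1}2}F_{\Phi_P}(\tau,\dots,\tau)\,e\big(\tfrac12p_2(P)\sigma+p_1(P)z\big).
\end{equation}
For fixed $P$, every $\phi\in\Sch(K_f^2)$ equals $\Phi_P$ for some $\Phi$ and $\eta$.
\end{prop}

\begin{proof}
Under our identifications the pairing $wv'+w'v$ becomes $\Tr(wv'+w'v)$. It is preserved by $G_d$, which gives the first claim.

An element $u\in K_f^\times$ sends $(A_P,\xi,1)$ to $(A_P,u\xi,u^{-1})$. Multiplication by $v\in K_f^\times$ commutes with $A_P$ and has determinant $Nv$, so
\[
\omega(g\cdot(A_P,v,w))=\mu(Nv)\,\nu(Nw)\,\omega(g\cdot(A_P,1,1)).
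\]
Now \eqref{eq:unfold} gives $O(\Phi;P,R)=w_{\Phi_P}(\xi)$. Since $\rho=\disc(P)N\xi$, we obtain \eqref{eq:byP}.

Given $\phi$, choose a compact open subgroup $U\subset G_d$ that fixes $\phi$ and lies in the kernel of $\mu\nu^{-1}\circ\det$. By Lemma \ref{lem:cutoff}, some compact open $C\subset M_d(\Af)$ meets the orbit of $A_P$ exactly in $U\cdot A_P$. Take $\Phi(A,v,w)=1_C(A)\phi(v,w)$, and take for $\eta$ the appropriate multiple of $1_U$. Then $\Phi_P$ is a nonzero multiple of $\phi$.
\end{proof}

\begin{cor}\label{cor:V}
If the datum has a base change to every totally real field of degree at most $d$, then $(\mathrm V_d)$ holds.
\end{cor}

\begin{proof}
Apply Lemma \ref{lem:hilbert} with $\gamma=\iota$ to each term of \eqref{eq:byP}.
\end{proof}

\section{From degree $d$ to degree $d-1$}\label{sec:t}

Now fix $t\in\Q_{>0}$. Let $C$ be the projection of the support of $\Phi$ to the variables $(v,w)$. Choose $\eta$ by Lemma \ref{lem:cutoff}(2), and define $\Phi^t\in\Sch(M_d(\Af))$ by
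\[
\Phi^t(A)=\mu(t)^d\int_{G_d}\Phi(g\cdot(A,te_1,e_1^*))\,\mu\nu^{-1}(\det g)\,\eta(g)\,dg .
\]
This time it is $\FA\Phi$ that has the same $C$, and we use the same $\eta$ for it.

\begin{prop}\label{prop:t}
We have $(\FA\Phi)^t=\widehat{\Phi^t}$ and
\begin{equation}\label{eq:byt}
\Omega_d(\Phi;\tau,\sigma,z)=\sum_{t\in\Q_{>0}}t^{d(k-1)/2}\,e(t\tau)\,\Theta_d(\Phi^t;\sigma,z).
\end{equation}
In particular $(\mathrm P_d)$ implies $(\mathrm A_d)$.
\end{prop}

\begin{proof}
The first claim holds because conjugation preserves the trace form.

Let $(P,R)$ correspond to $t,c,(Q,S)$ under Lemma \ref{lem:euclid}. Choose a rational triple $y'=(A',v',w')$ with invariants $(Q,S)$, and put
\[
A=\begin{pmatrix}c&w'\\v'&A'\end{pmatrix},\qquad y=(A,te_1,e_1^*).
\]
By the Schur complement formula, $\det(x-A)=Q\cdot(x-c-S/Q)=P$. By Cramer's rule, $e_1^*(x-A)^{-1}e_1=Q/P$. So $y$ has invariants $(P,R)$.

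Modulo $e_1$, the column $A^je_1$ with $j\ge1$ is $A'^{\,j-1}v'$ plus a combination of the $A'^{\,i}v'$ with $i<j-1$. The same holds for rows. Hence
\[
\delta^+(y)=t^d\delta^+(y'),\qquad \delta^-(y)=\delta^-(y').
\]
An element $h\in G_{d-1}$ fixes $c$ and $(te_1,e_1^*)$, and replaces $y'$ by $h\cdot y'$. Therefore
\[
\omega(gh\cdot y)=\mu\nu^{-1}(\det g)\,\mu(t)^d\,\omega(h\cdot y'),
\]
and \eqref{eq:unfold} gives
\[
O(\Phi;P,R)=O((\Phi^t)_c;Q,S).
\]
Insert this and the three formulas of Lemma \ref{lem:euclid} in the definition of $\Omega_d$. The result is \eqref{eq:byt}. The rearrangement is justified by Lemma \ref{lem:basic}.
\end{proof}

\section{Putting it all together}\label{sec:together}

Every $\Psi\in\Sch(M_d(\Af))$ is a finite sum of products $\varphi\otimes\Phi$, where $\varphi\in\Sch(\Af)$ is a function of the corner entry and $\Phi\in\Sch(X_{d-1}(\Af))$. For such a product,
\[
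\Theta_d(\varphi\otimes\Phi;\sigma,z)=\vartheta_\varphi(\sigma,z)\,\Omega_{d-1}(\Phi;\sigma,\sigma,z),
\]
where $\vartheta_\varphi(\sigma,z)=\sum_{c\in\Q}\varphi(c)e(c^2\sigma/2+cz)$.

\begin{prop}\label{prop:step}
Let $d\ge1$ and assume $(\mathrm A_{d-1})$. Then $(\mathrm P_d)$ holds if and only if $(\mathrm V_{d-1})$ holds on the locus $\tau=\sigma$.
\end{prop}

\begin{proof}
In block form the trace pairing is
\[
\Tr\begin{pmatrix}c&w\\v&A\end{pmatrix}\begin{pmatrix}c'&w'\\v'&A'\end{pmatrix}=cc'+wv'+w'v+\Tr AA'.
\]
So the Fourier transform of $\varphi\otimes\Phi$ is $\widehat\varphi\otimes\FV\FA\Phi$. Poisson summation in one variable gives $\vartheta_\varphi(-1/\sigma,z/\sigma)=J_1\vartheta_{\widehat\varphi}(\sigma,z)$. Using this and $(\mathrm A_{d-1})$, the left side of $(\mathrm P_d)$ is
\[
J_1J_{d-1}\,\vartheta_{\widehat\varphi}(\sigma,z)\,\Omega_{d-1}(\FA\Phi;-1/\sigma,\sigma,z).
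\]
Since $J_d=\sigma^{(d-1)k}J_1J_{d-1}$, the right side is
\[
J_1J_{d-1}\,\vartheta_{\widehat\varphi}(\sigma,z)\,\sigma^{(d-1)k}\,\Omega_{d-1}(\FV\FA\Phi;\sigma,\sigma,z).
\]
The map $\FA$ is bijective, and $\varphi$ can be chosen so that the holomorphic function $\vartheta_{\widehat\varphi}$ is not identically zero. The claim follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}, assuming (1)}

The identities $(\mathrm A_0)$ and $(\mathrm V_0)$ are trivial. Corollary \ref{cor:V} gives $(\mathrm V_d)$ for $d<n$. If $1\le d\le n$ and $(\mathrm A_{d-1})$ is known, Proposition \ref{prop:step} gives $(\mathrm P_d)$, and Proposition \ref{prop:t} gives $(\mathrm A_d)$. By induction, (1) implies all the identities stated. The assertion about newforms follows from Theorem \ref{thm:di}. \qed

\subsection{Proof of Theorem \ref{thm:classical}}

By Lemma \ref{lem:basic} and Proposition \ref{prop:P}, we have $F_P=\disc(P)^{(k-1)/2}F_\phi$ with $\phi=\Phi^0_P$. By \eqref{eq:phiP}, $\phi$ is a finite linear combination of the characteristic functions of the sets $(L\times L^\vee)\otimes\widehat\Z$, where $L$ is a lattice stable under $\Ord=\Z[\theta]$.

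At each prime $p$, such a function is fixed by $r(\iota)$ and by $r(n(b))$ for $b\in\Ord\otimes\Z_p$. These elements generate $SL_2(\Ord\otimes\Z_p)$, because the ring is semilocal. So $\phi$ is fixed by $SL_2(\Ord)$. By Lemma \ref{lem:hilbert}, $F_P$ is modular for this group and has no constant term at any cusp.

If $\Ord$ is maximal, then \eqref{eq:af} is the sum of $\alpha(N\mathfrak a)\beta(N\mathfrak b)$ over $\mathfrak a\mathfrak b=(R(\theta))$. This is the Hecke eigenvalue of the base change at the ideal $(\xi)\mathfrak d$, where $\mathfrak d=(P'(\theta))$ is the different. This proves (1), and with it the statement about $\tau$ in (2).

Equation \eqref{eq:main} is $(\mathrm A_d)$ for $\Phi^0$. Invariance under $\sigma\mapsto\sigma+2$ and $z\mapsto z+1$ is clear. The substitution $x\mapsto x-1$ preserves $a_f$ and $t$, and sends $(p_1,p_2)$ to $(p_1+d,\,p_2+2p_1+d)$. Hence
\[
\Omega_d(\tau,\sigma,z+\sigma)=e(-d\sigma/2-dz)\,\Omega_d(\tau,\sigma,z).
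\]
These are the transformation laws claimed.

It remains to check the cusps. The shift $\sigma\mapsto\sigma+1$ replaces $\Phi$ by $\psi(-\frac12\Tr A^2)\Phi$. Together with $(\mathrm A_d)$, this shows that every $SL_2(\Z)$-translate of $\Omega_d$ in $(\sigma,z)$ has the form $\Omega_d(\Phi')$. All its exponents satisfy
\[
d\,p_2-p_1^2=\sum_{i<j}(x_i-x_j)^2>0,
\]
which is the cusp condition. \qed

\subsection{Proof of Corollary \ref{cor:main}}

Let $g_j$ be a basis of the cusp forms of weight $dk$ on $SL_2(\Z)$. By Theorem \ref{thm:classical},
\[
\Omega_d(\tau,\sigma,0)=\sum_{t,n}C(t,n)\,e(t\tau+n\sigma/2)=\sum_jg_j(\tau)h_j(\sigma),
\]
where the $h_j$ are cusp forms of weight $\kappa$ on the theta group. They satisfy $h_j(i/y)=i^{k\binom d2}y^\kappa h_j(iy)$. The function $\Lambda(s)$ is the Mellin transform of $\sum_j\langle g_j,g\rangle h_j(iy)$, which proves (1).

For (2), apply Deligne's bound \cite{De} to the $g_j$ and Hecke's mean square bound to the $h_j$. If $d$ is even, the $h_j$ are cusp forms of integral weight on $\Gamma(4)$, so Deligne's bound applies to them as well. \qed

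\section{Recovering base change}\label{sec:converse}

We finish the proof of Theorem \ref{thm:main} by showing that (2) implies (1). No automorphy is assumed in this section.

Let $K=\Q[x]/(P)$ be a totally real field of degree $d<n$. By Proposition \ref{prop:t}, $(\mathrm P_d)$ gives $(\mathrm A_d)$. By Proposition \ref{prop:step}, $(\mathrm P_{d+1})$ then gives
\begin{equation}\label{eq:diag}
\Omega_d(\Phi;-1/\sigma,\sigma,0)=\sigma^{dk}\,\Omega_d(\FV\Phi;\sigma,\sigma,0)
\end{equation}
for every $\Phi$. This is a sum over all polynomials, and it sees only the diagonal. We remove these two restrictions in turn. For $\phi\in\Sch(K_f^2)$ put
\[
E_\phi=F_\phi|_k\iota-F_{\widehat\phi}.
\]

\subsection{Isolating one field}

Multiply $\Phi$ by the characteristic function of the condition
\[
\det(x-A)\equiv P\pmod{j!\,\widehat\Z[x]}.
\]
This operation preserves $\Sch(X_d(\Af))$ and commutes with $\FV$. It restricts both sides of \eqref{eq:diag} to the polynomials in $P+j!\,\Z[x]$. Both series converge absolutely, so as $j\to\infty$ only $P$ survives. By Proposition \ref{prop:P}, including its last assertion,
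\begin{equation}\label{eq:E}
E_\phi(\sigma,\dots,\sigma)=0\qquad\text{for all }\phi\in\Sch(K_f^2),\ \sigma\in\HH .
\end{equation}

\subsection{Leaving the diagonal}

Let $a\in K^\times$, with conjugates $a_1,\dots,a_d$. We have $\iota\,m(a)=m(a)^{-1}\iota$. So the upper triangular case of Lemma \ref{lem:hilbert} gives
\[
E_\phi|_km(a)=E_{r(m(a))\phi}.
\]
By \eqref{eq:E}, $E_\phi$ vanishes at every point $(ia_1^2,\dots,ia_d^2)$. These points are dense in $i\R_{>0}^d$, and $E_\phi$ is holomorphic on $\HH^d$. Hence $E_\phi=0$ for all $\phi$. By Lemma \ref{lem:hilbert}, the datum has a base change to $K$. This completes the proof of Theorem \ref{thm:main}. \qed

\end{document}
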